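\documentclass{amsart}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dimL}{\dim_{\mathrm{L}}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

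\title[The Kaplan--Yorke formula for stationary measures]{Exact dimensionality and the Kaplan--Yorke formula for stationary measures of random $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\nu$ be any Borel probability measure with a logarithmic moment on the $C^1$ diffeomorphisms, or $C^1$ self-embeddings, of a compact manifold, and let $\mu$ be an ergodic $\nu$-stationary measure that is not invariant. Suppose that each slow Oseledets space is almost surely transverse to any given subspace of complementary dimension. We prove that $\mu$ is exact dimensional, and that its dimension is given by the Kaplan--Yorke formula in terms of the Furstenberg entropy and the Lyapunov exponents. The exponents may have any signs and multiplicities, and no domination, separation, or discreteness is assumed. In particular, the formula holds for all small $C^1$ perturbations of Zariski dense affine iterated function systems, in every dimension.
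\end{abstract}

\maketitle

\section{Introduction}

One would like to read off the dimension of a stationary measure from its entropy and its Lyapunov exponents. Mukherjee \cite{Muk} recently did this for random $C^1$ diffeomorphisms with an arbitrary driving measure when all exponents are equal and negative, and asked what happens with several exponents. The usual approach to that question goes through invariant manifolds and a Ledrappier--Young formula. It requires more than $C^1$ regularity, and it expresses the dimension as a sum of partial dimensions that remain unknown. We show that a single non-degeneracy condition on the derivative cocycle gives both the existence of the dimension and its value. The result holds for $C^1$ maps, arbitrary driving measures, and arbitrary Lyapunov spectrum.

\subsection{Setup and statement}
Let $M$ be a compact smooth manifold of dimension $d\ge1$, possibly with boundary. We embed $M$ in a Euclidean space and use the induced distance and Riemannian metric; the results do not depend on this choice. All logarithms are to base $2$. For a Borel probability measure $\mu$ on $M$, let $\underline d_\mu(x)$ and $\overline d_\mu(x)$ be the lower and upper limits of $\log\mu(B(x,\varrho))/\log\varrho$ as $\varrho\to0$. If both equal one constant almost everywhere, then $\mu$ is \emph{exact dimensional}, and the constant is written $\dim(\mu)$.

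Let $G$ be the Polish semigroup of $C^1$ embeddings $M\to M$. If $M$ is closed, then $G=\Diff^1(M)$. If $M$ is a ball, then $G$ contains the maps of an iterated function system. Write $L(f)\ge1$ for the bi-Lipschitz constant of $f\in G$. Throughout, $\nu$ is a Borel probability measure on $G$ with
\begin{equation}\label{eq:moment}
\int_G\log L(f)\dd\nu(f)<\infty,
\end{equation}
and $\mu=\int f_*\mu\dd\nu(f)$ is an ergodic $\nu$-stationary probability measure. For closed $M$, \eqref{eq:moment} is the moment condition of \cite{Muk}. The \emph{Furstenberg entropy} is
\[
h=h^{\mathrm F}_\mu(\nu):=\int_G D(f_*\mu\|\mu)\dd\nu(f),
\]
where $D(\cdot\|\cdot)$ is relative entropy. It vanishes exactly when $\mu$ is \emph{invariant}, meaning that $f_*\mu=\mu$ for $\nu$-almost every $f$.

Let $\lambda_1>\dots>\lambda_\ell$ be the Lyapunov exponents of the derivative cocycle, with multiplicities $d_1,\dots,d_\ell$. Put $q_k:=d_1+\dots+d_k$ and $q_0:=0$. For $s\in[0,d]$ set
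\[
\kappa_i(s):=\min\{d_i,(s-q_{i-1})^+\},\qquad
\Lambda(s):=\sum_{i=1}^\ell\lambda_i\kappa_i(s).
\]
The vector $\kappa(s)$ distributes $s$ dimensions among the exponents, starting with the largest, and $\Lambda$ is concave. We define the \emph{Lyapunov dimension} of $\mu$ by
\[
\dimL(\mu):=\max\{s\in[0,d]:h+\Lambda(s)\ge0\}.
\]

For $\omega=(f_j)_{j\ge0}$ write $f^{(n)}:=f_{n-1}\circ\dots\circ f_0$. For $1\le k<\ell$, the \emph{slow space}
\[
S^k(\omega,x):=\Bigl\{v\in T_xM:\limsup_{n\to\infty}\tfrac1n\log|D_xf^{(n)}v|\le\lambda_{k+1}\Bigr\}
\]
has codimension $q_k$ almost surely. Let $\xi^k_x$ be its law when $\omega$ has law $\nu^{\otimes\N}$. We say that $(\nu,\mu)$ is in \emph{general position} if, for $1\le k<\ell$ and $\mu$-almost every $x$,
\begin{equation}\label{eq:GP}
\xi^k_x\{S:S\cap W\ne\{0\}\}=0\quad\text{for every $q_k$-dimensional subspace }W\subset T_xM.
\end{equation}
This condition is purely qualitative, and it is vacuous if $\ell=1$.

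\begin{theorem}\label{thm:main}
Let $\nu$ satisfy \eqref{eq:moment}, and let $\mu$ be an ergodic $\nu$-stationary measure such that $(\nu,\mu)$ is in general position. Suppose that $\mu$ is not invariant, or that $\lambda_1<0$. Then $\mu$ is exact dimensional and
\[
\dim(\mu)=\dimL(\mu).
\]
\end{theorem}

One of the two inequalities holds unconditionally.

\begin{theorem}\label{thm:upper}
Let $\nu$ satisfy \eqref{eq:moment}. Every ergodic $\nu$-stationary measure $\mu$ satisfies $\overline d_\mu(x)\le\dimL(\mu)$ for $\mu$-almost every $x$.
\end{theorem}

We give three applications, which are proved in Appendix~\ref{app}. On a surface there is only one way for general position to fail.

\begin{corollary}\label{cor:surface}
Let $d=2$ and suppose that $\mu$ is not invariant. Then $\mu$ is exact dimensional with $\dim(\mu)=\dimL(\mu)$, unless there are two distinct exponents and the slow line $S^1(\omega,x)$ almost surely depends only on $x$.
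\end{corollary}

In every dimension, the theorem applies to $C^1$-open sets of systems.

\begin{corollary}\label{cor:open}
Let $\nu_0$ be one of the following.
\begin{enumerate}
\item[(i)] A finitely supported law on invertible affine contractions that send a closed ball $M\subset\R^d$ into its interior, and whose linear parts generate a group with Zariski closure containing $\SL_d(\R)$.
\item[(ii)] A law on $\SL_{d+1}(\R)$, acting on $M=\mathbb{RP}^d$, with $\int\log\|g\|\dd\nu_0(g)<\infty$ and with support generating a Zariski dense subgroup.
\end{enumerate}
Then every ergodic $\nu_0$-stationary measure $\mu$ is exact dimensional with $\dim(\mu)=\dimL(\mu)$. If $\nu_0$ is finitely supported, this remains true after any sufficiently small perturbation of its weights and of its maps in the $C^1$ topology.
\end{corollary}

Overlaps are allowed here. If a finite family of contractions sends its attractor to pairwise disjoint sets, then $\dd f_*\mu/\dd\mu=1/\nu(\{f\})$ on the image of the attractor under $f$. In that case $h$ is the Shannon entropy of $\nu$.

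The last application concerns sets. Let $\sigma_1(A)\ge\dots\ge\sigma_d(A)$ be the singular values of a matrix $A$, and for $s\in[0,d]$ put $\phi^s(A):=\prod_i\sigma_i(A)^{\min\{1,(s-i+1)^+\}}$. Let $\cF\subset G$ be a finite family of contractions of a closed ball $M\subset\R^d$ into its interior, with attractor $K$. Let $\cF^n$ be the family of compositions of length $n$, and put
\[
P(s):=\lim_{n\to\infty}\frac1n\log\sum_{f\in\cF^n}\max_{x\in K}\phi^s(D_xf).
\]
Call $\cF$ \emph{dominated} if, for each $1\le k<d$, the ratio $\sigma_{k+1}(D_xf)/\sigma_k(D_xf)$ decays exponentially in $n$, uniformly over $f\in\cF^n$ and $x\in K$. In that case a slow space $S^k(\omega,x)$ of codimension $k$ is defined for all $\omega\in\cF^\N$ and $x\in K$ \cite{BG}.

\begin{corollary}\label{cor:set}
Suppose that $\cF$ is dominated and that the sets $f(K)$, $f\in\cF$, are disjoint. Suppose also that for every $x\in K$, $1\le k<d$, and $k$-plane $W$, there is $\omega$ with $S^k(\omega,x)\cap W=\{0\}$. Then the Hausdorff and box dimensions of $K$ both equal $\max\{s\in[0,d]:P(s)\ge0\}$.
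\end{corollary}

\subsection{Discussion}
The case $\ell=1$ of Theorem~\ref{thm:main} is, for closed $M$, the main theorem of Mukherjee \cite{Muk}. When $\ell>1$ and $\lambda_1<0$, he shows that the pointwise dimensions lie between $h/|\lambda_\ell|$ and $h/|\lambda_1|$, and he asks whether his theorem extends to this case \cite[\S1.2]{Muk}. Theorem~\ref{thm:main} answers the question for systems in general position, and it also allows zero and positive exponents. Theorem~\ref{thm:upper} sharpens his upper bound.

With several exponents, exact dimensionality was proved for affine systems by Feng \cite{Feng}, and for discrete random walks on projective and flag spaces by Rapaport \cite{Rap21} and Ledrappier--Lessa \cite{LL}. For nonlinear maps it was proved by Brown--Rodriguez Hertz \cite{BRH} when all exponents are negative, and by Brown--Lee \cite{BL} when all are nonzero. These two papers assume $C^{1+\alpha}$ regularity and a discrete driving measure of finite entropy. They do not need general position, and their formulas involve partial dimensions that $h$ and the exponents do not determine.

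The expression for the dimension originates with Kaplan and Yorke \cite{KY}. Ledrappier--Young \cite{LY} proved the version without the term $h$ for sample measures of smooth random diffeomorphisms, under absolute continuity assumptions on the noise. For stationary measures, the first theorem of this kind under irreducibility assumptions is that of B\'ar\'any--Hochman--Rapaport \cite{BHR} on planar self-affine measures. It was developed further in \cite{HR,Rap24}, and for $\mathbb{RP}^2$ by Li--Pan--Xu \cite{LPX}. The closest results to ours are recent. Li--Pan--Zhang \cite{LPZ} treat Zariski dense affine systems in all dimensions, so the unperturbed affine cases of our corollaries should be credited to them. Li--Pan--Tong--Xu \cite{LPTX} treat nonlinear systems in dimension two, using a Ledrappier--Young decomposition. For finite $C^1$ iterated function systems, Feng--Simon prove the upper bound with Shannon entropy in place of $h$ \cite{FS1}, and equality for almost every parameter in transversal families \cite{FS2}. Theorem~\ref{thm:main} applies to individual nonlinear systems in every dimension. Its proof uses none of these results.

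Our main tool, Theorem~\ref{thm:linear} below, is a statement of Marstrand type about arbitrary measures under long products from a linear cocycle. It is related to the projection theorem of Wu \cite{Wu}, and to those of Orponen--Shmerkin \cite{OS} and Cohen--Shmerkin--Wang--Zakharov \cite{CSWZ} for sets of directions that are non-concentrated at every scale. We need ellipsoids with any number of distinct axes, and we have only the qualitative hypothesis \eqref{eq:GP}, so we give an independent proof.

Neither hypothesis of Theorem~\ref{thm:main} can simply be omitted. Bernoulli measures on Bedford--McMullen carpets have a non-random slow line, and their dimension is usually less than $\dimL$ \cite{McM}. The point mass at the origin is invariant under a Zariski dense random walk by toral automorphisms, and it is in general position with $\dimL=d$. We do not decide whether exact dimensionality holds in $C^1$ without general position, and we do not compute $h$ in the presence of overlaps.

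\section*{Acknowledgments}
Several ideas below are borrowed. Passing to a long convolution and linearizing on a compact set of maps follows \cite{Muk}. The use of magnifications and of the chain rule across scales is as in Hochman--Shmerkin \cite{HS}. Deducing translation invariance from incompatible product structures is modeled on the high entropy method of Einsiedler--Katok \cite{EK}. The Jacobian argument in Section~\ref{sec:linear} is an instance of compensated compactness \cite{Tartar}, and inequality \eqref{eq:kruzhkov} is Kruzhkov's entropy condition \cite{Kru}. The alternative in Corollary~\ref{cor:surface} is the one in the measure rigidity theorem of \cite{BRH17}, and Lemma~\ref{lem:criterion} resembles the uniform expansion and gap conditions of \cite{BEFRH}.

\section{Proof}

\subsection{Proof outline}
The upper bound is a covering argument. The lower bound rests on the following theorem, which involves only the derivative cocycle. Fix an integer $a>\max_i|\lambda_i|$, and let $B$ denote the closed unit ball of a tangent space.

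\begin{theorem}\label{thm:linear}
Suppose that $(\nu,\mu)$ is in general position. Let $\ep>0$, and let $\cV$ be a finite $\frac{\ep}{2d}$-dense subset of $[-a,a]$. For $x\in M$ and a Borel probability measure $m$ on $T_xM$, consider the following property of $(f,z)\in G\times T_xM$:
\begin{equation}\label{eq:linear}
m\bigl(z+(D_xf)^{-1}B\bigr)\le2^{-n(\Lambda(s)-\ep)}\max_{v\in\cV}2^{nsv}\,m\bigl(z+2^{-nv}B\bigr)\quad\text{for all }s\in[0,d].
\end{equation}
Let $p_n(x)$ be the supremum over $m$ of the $(\nu^{*n}\otimes m)$-probability that \eqref{eq:linear} fails. Then $\int p_n\dd\mu\to0$ as $n\to\infty$.
\end{theorem}

To prove it, we record the logarithmic masses of boxes adapted to the Oseledets splitting and pass to a scaling limit, which we call a profile (Section~\ref{sec:profiles}). If a profile is linear, then the associated tangent measures are exact products along the splitting. General position forces such products to be very special, and this shows that the gradient of a linear profile has the form $\kappa(s)$ (Section~\ref{sec:linear}). It follows that every profile yields a solution of the Hamilton--Jacobi equation $\partial_\tau H=\Lambda(\partial_\sigma H)$, where $\tau$ is time and $\sigma$ is logarithmic scale. Submodularity of information gives a minimum principle for this solution, and that principle is \eqref{eq:linear} (Section~\ref{sec:minimum}).

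Since \eqref{eq:linear} is uniform in $m$, we can fix one large $n$ and apply it at all small scales of $M$, where $f^{(n)}$ is nearly linear. It compares an ellipsoid with round balls, so it can be iterated without following any direction for more than $n$ steps. This is why $C^1$ regularity is enough. We carry out the iteration for moment sums of order slightly larger than one (Section~\ref{sec:moment}), and finish with the Borel--Cantelli lemma (Section~\ref{sec:final}).

\subsection{Partitions and the two-sided extension}
The letter $C$ denotes constants that, unless stated otherwise, depend only on $M$. For $r\ge0$ an integer, let $\cQ_r$ be the partition of $M$ by the ambient dyadic cubes of side $2^{-r}$. A subset of $M$ of diameter at most $K2^{-r}$, where $K\ge1$, meets at most $CK^d$ atoms of $\cQ_r$.

Let $\Pi_x$ be the orthogonal projection onto $T_xM$. If $\cK\subset G$ is compact, then equicontinuity of the derivatives gives $\varrho>0$ such that
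\begin{equation}\label{eq:linearize}
\tfrac12|D_xf\,\Pi_x(y-y')|\le|f(y)-f(y')|\le2|D_xf\,\Pi_x(y-y')|
\end{equation}
for all $f\in\cK\cup\{\mathrm{id}\}$, $x\in M$, and $y,y'\in M\cap B(x,\varrho)$.

Let $\PP$ be the law of the stationary process $\zeta=(f_j,x_j)_{j\in\Z}$ in which $x_{j+1}=f_j(x_j)$, the point $x_0$ has law $\mu$, and the \emph{future} $(f_j)_{j\ge0}$ has law $\nu^{\otimes\N}$ and is independent of the \emph{past} $(x_0,(f_j,x_j)_{j<0})$. The shift $F$ is invertible and ergodic.

Identify each $T_xM$ with $\R^d$ by a Borel family of isometries, and put $A_j:=D_{x_0}f^{(j)}$. The two-sided Oseledets theorem \cite[Chapter~4]{Viana} gives an equivariant splitting $\R^d=\bigoplus_iE_i(\zeta)$, with uniform growth rates on the $E_i$ and subexponential angles between them. Thus, almost surely, there are $K_n(\zeta)=2^{o(n)}$ with
\begin{equation}\label{eq:oseledets}
K_n^{-1}\max_i2^{j\lambda_i}|v_i|\le\Bigl|A_j\sum_iv_i\Bigr|\le K_n\max_i2^{j\lambda_i}|v_i|
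\qquad(0\le j\le n,\ v_i\in E_i).
\end{equation}
The space $U^k:=E_1\oplus\dots\oplus E_k$ depends only on the past. Its complement $E_{k+1}\oplus\dots\oplus E_\ell$ is $S^k$, whose conditional law given the past is $\xi^k_{x_0}$.

\begin{lemma}\label{lem:entropy}
We have $h<\infty$. For every $n$, we have $f_*\mu\ll\mu$ for $\nu^{*n}$-almost every $f$, and $(\nu^{*n}\otimes\mu)$-almost everywhere
\[
J_r(f,x):=\frac{\mu(f^{-1}\cQ_r(f(x)))}{\mu(\cQ_r(f(x)))}\xrightarrow[r\to\infty]{}J(f,x):=\frac{\dd f_*\mu}{\dd\mu}(f(x)).
\]
Here $J_r:=0$ if the denominator vanishes. Moreover, $\frac1n\log J(f^{(n)},x_0)\to h$ in $L^1(\PP)$.
\end{lemma}

\begin{proof}
The number $h$ is the mutual information of $f_0$ and $x_1$. It is therefore the limit of the mutual information of $f_0$ and $\cQ_r(x_1)$, which equals $H_\mu(\cQ_r)-\int H_\mu(f^{-1}\cQ_r)\dd\nu(f)$. An atom of $f^{-1}\cQ_r$ meets at most $CL(f)^d$ atoms of $\cQ_r$, so $h\le\int\log(CL^d)\dd\nu<\infty$. Hence $f_*\mu\ll\mu$ for $\nu$-almost every $f$, and this passes to compositions. The martingale theorem gives $J_r\to J$. Finally, the chain rule gives $J(f^{(n)},x_0)=\prod_{j<n}J(f_j,x_j)$, and we apply the ergodic theorem.
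\end{proof}

The next lemma lets us change the shape of a neighborhood of a typical point.

\begin{lemma}\label{lem:mass}
Let $m$ be a Borel probability measure on a Euclidean space of dimension $e$, and let $z$ have law $m$.
\begin{enumerate}
\item[(i)] If every translate of a Borel set $\Gamma=-\Gamma$ meets at most $N$ atoms of a countable Borel partition $\cP$, then $\E[m(z+\Gamma)/m(\cP(z))]\le N$.
\item[(ii)] If $\Gamma\subset K\Gamma'$, where $\Gamma,\Gamma'$ are symmetric convex bodies and $K\ge1$, then $\E[m(z+\Gamma)/m(z+\Gamma')]\le C_eK^e$.
\item[(iii)] If $\cP$ is a grid of parallelepipeds and $\Gamma$ is a closed copy of one of them centered at $0$, then $m(z+\Gamma)/m(\cP(z))$ and its inverse have expectation at most $C_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fubini, the expectation in (i) is $\int\sum_{P\in\cP}m(P\cap(y+\Gamma))/m(P)\dd m(y)\le N$, where null atoms are omitted. For (ii), John's theorem lets us assume that $\Gamma'$ is comparable to the unit ball. We then apply (i) to a grid of cubes whose side depends only on $e$ and is small enough that $\cP(z)\subset z+\Gamma'$. Part (iii) follows from (i), (ii), and the inclusion $\cP(z)\subset z+2\Gamma$.
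\end{proof}

By Markov's inequality, the logarithms of these ratios have exponential upper tails. In particular, if each of two bodies is contained in $2^{o(n)}$ times the other, then their logarithmic masses around $z$ differ by $o(n)$ in probability. This holds simultaneously for polynomially many pairs of bodies.

\subsection{Mass profiles}\label{sec:profiles}
A \emph{sample} is a random triple $(\zeta,m,z)$ with the following properties. The process $\zeta$ has law $\PP$, and $m$ is a random Borel probability measure on $\R^d$. The future of $\zeta$ is independent of the pair formed by its past and $m$. Given $(\zeta,m)$, the point $z$ has law $m$.

Two operations preserve the class of samples. We may replace $(\zeta,m,z)$ by $(F^j\zeta,(cA_j)_*m,cA_jz)$, for fixed $j\ge0$ and $c>0$. We may also replace $m$ by its normalized restriction to the unit lattice cube containing $z$.

For $t\in\R^\ell$, define a box and its information by
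\[
\Gamma_\zeta(t):=\Bigl\{\sum_iv_i:v_i\in E_i(\zeta),\ |v_i|\le2^{-t_i}\Bigr\},\qquad I(t):=-\log m(z+\Gamma_\zeta(t)).
\]
Given one sample for each $n$ in an infinite subset of $\N$, put
\[
V_n(t):=\frac{I(nt)-I(0)}{n}.
\]
By Lemma~\ref{lem:mass}, the sequence $V_n(t)$ is tight for each $t$. A \emph{profile} is any limit in law of such a sequence $(V_n(t))_{t\in\Q^\ell}$.

Write $e_1,\dots,e_\ell$ for the standard basis of $\R^\ell$. Put $\one:=(1,\dots,1)$, $\lambda:=(\lambda_1,\dots,\lambda_\ell)$, and
\[
\iota(\tau,\sigma):=\tau\lambda+\sigma\one,\qquad\Omega:=(0,1)\times(-a,a).
\]
By \eqref{eq:oseledets}, for $0\le j\le n$ the ellipsoid $A_j^{-1}(2^{-r}B)$ agrees with $\Gamma_\zeta(\iota(j,r))$ up to a factor $K_n$.

\begin{lemma}\label{lem:profile}
Let $V$ be a profile.
\begin{enumerate}
\item[(i)] Almost surely, $V$ extends to a Lipschitz function on $\R^\ell$ with $0\le\partial_iV\le d_i$, and with $\partial_i\partial_{i'}V\le0$ as a distribution for $i\ne i'$.
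\item[(ii)] For $p\in\Omega$ and $\delta>0$, the function $V^{p,\delta}(t):=\delta^{-1}\bigl(V(\iota(p)+\delta t)-V(\iota(p))\bigr)$ is a profile.
\end{enumerate}
Moreover, a limit in law of profiles is a profile.
\end{lemma}

\begin{proof}
Choose orthonormal bases of the $E_i(\zeta)$ measurably. For $t\in\Z^\ell$, let $\cP_t$ be the product of the dyadic grids of side $2^{-t_i}$ in $E_i$. By Lemma~\ref{lem:mass}, we may compute $V$ using $-\log m(\cP_{\lfloor nt\rfloor}(z))$ in place of $I(nt)$. For $t,t'\in\Z^\ell$, summing over the atoms of $\cP_{t\vee t'}$ gives
\[
\E\frac{m(\cP_t(z))}{m(\cP_{t\vee t'}(z))}\le2^{\sum_id_i(t_i'-t_i)^+},\qquad
\E\frac{m(\cP_t(z))\,m(\cP_{t'}(z))}{m(\cP_{t\vee t'}(z))\,m(\cP_{t\wedge t'}(z))}\le1.
\]
Here $\vee$ and $\wedge$ are taken coordinatewise. For the second bound we used that an atom of $\cP_{t\vee t'}$ is the intersection of an atom of $\cP_t$ and an atom of $\cP_{t'}$ lying in the same atom of $\cP_{t\wedge t'}$. Monotonicity and Markov's inequality now give the bounds on $\partial_iV$, as well as $V(t\vee t')+V(t\wedge t')\le V(t)+V(t')$. This proves (i).

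The $V_n$ are monotone and $V$ is continuous. Hence the convergence is locally uniform on $\R^\ell$ in any coupling for which it holds almost surely on $\Q^\ell$.

For (ii), write $p=(\tau,\sigma)$, $j=\lfloor\tau n\rfloor$, and $n'=\lfloor\delta n\rfloor$. Assign to $n'$ the sample $(F^j\zeta,(2^{\sigma n}A_j)_*m,2^{\sigma n}A_jz)$. By \eqref{eq:oseledets}, the preimage of $\Gamma_{F^j\zeta}(n't)$ under $2^{\sigma n}A_j$ agrees with $\Gamma_\zeta(n\iota(p)+n\delta t)$ up to a factor $2^{o(n)}$. So these samples have profile $V^{p,\delta}$. The last assertion follows by a diagonal argument.
\end{proof}

\subsection{Linear profiles}\label{sec:linear}
From here to the end of Section~\ref{sec:moment}, we assume general position. It enters the proof only through the next lemma. If $\R^d=U\oplus S$, we say that a measure is a \emph{product along $(U,S)$} if it is a convolution $\alpha*\beta$ of Radon measures $\alpha$ on $U$ and $\beta$ on $S$.

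\begin{lemma}\label{lem:rigidity}
Let $U\subset\R^d$ be a subspace of dimension $q$, where $0<q<d$. Let $\xi$ be a probability measure on subspaces of codimension $q$ such that $\xi\{S:S\cap W\ne\{0\}\}=0$ for every $q$-plane $W$. Let $\rho$ be a Radon measure with $0\in\supp\rho$ and $\liminf_{R\to\infty}R^{-d}\rho(RB)<\infty$. If $\rho$ is a product along $(U,S)$ for $\xi$-almost every $S$, then $\rho$ is supported on $U$ or is invariant under all translations by $U$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the image of $\supp\rho$ in $\R^d/U$. It contains $0$, and we may suppose that it contains some $y_0\ne0$. For each admissible $S$, write $\rho=\alpha_S*\beta_S$, and let $T_S:\R^d/U\to S$ be the inverse of the quotient map. The image $\bar\beta_S$ of $\beta_S$ in $\R^d/U$ has support $\Sigma$.

Fix one admissible $S'$ and put $\alpha:=\alpha_{S'}$. Let $\alpha_{S,y}$ be the translate of $\alpha_S$ by $T_Sy-T_{S'}y\in U$. Writing both product decompositions in the coordinates $U\oplus S'$ gives
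\[
\alpha_{S,y}(\varphi)\dd\bar\beta_S(y)=\alpha(\varphi)\dd\bar\beta_{S'}(y)\qquad(\varphi\in C_c(U)).
\]
Hence $\alpha_{S,y}(\varphi)\alpha(\varphi')=\alpha_{S,y}(\varphi')\alpha(\varphi)$ for $\bar\beta_S$-almost every $y$, and by continuity for every $y\in\Sigma$. That is, $\alpha_{S,y}$ is proportional to $\alpha$. Taking $y=0$ and $y=y_0$, we see that $T_Sy_0-T_{S'}y_0$ lies in the closed subgroup $U'\subset U$ of translations that preserve $\alpha$ up to a scalar.

If $U'\ne U$, there is a nonzero linear form $\psi$ on $U$ with $\psi(U')\subset\Z$. For $N\in\Z$, the affine space $T_{S'}y_0+\psi^{-1}(N)$ has dimension $q-1$ and misses $0$, so it spans a $q$-plane $W_N$. Almost every $S$ contains the nonzero vector $T_Sy_0\in\bigcup_NW_N$, contrary to the hypothesis on $\xi$. Thus $U'=U$, and $\alpha$ is Lebesgue measure on $U$ multiplied by the exponential of an affine function. The growth bound forces this function to be constant.
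\end{proof}

\begin{proposition}\label{prop:linear}
If a profile has the form $V(t)=\gamma\cdot t$ for a random vector $\gamma$, then almost surely $\gamma=\kappa(\gamma_1+\dots+\gamma_\ell)$.
\end{proposition}

\begin{proof}
We have $0\le\gamma_i\le d_i$. It therefore suffices to fix $1\le k<\ell$ and prove that, almost surely,
\begin{equation}\label{eq:theta}
\Theta(\gamma):=\sum_{i\le k<i'}(\lambda_i-\lambda_{i'})(d_i-\gamma_i)\gamma_{i'}=0.
\end{equation}
We will realize $\Theta$ as the large-scale Jacobian of a map whose small-scale Jacobian vanishes. In this proof, $o(n)$ is understood in probability.

\emph{Step 1: two potentials.} Take samples with $V_n\to V$, and put $\gamma^n_i:=\min\{V_n(e_i),d_i\}$. Then $\gamma^n\to\gamma$ in law, and $V_n(t)-\gamma^n\cdot t\to0$ locally uniformly in probability. Keeping $\gamma^n$ unchanged, replace $m$ by its normalized restriction to the unit lattice cube $Q$ containing $z$. Before this replacement, $-\log m(Q)=I(0)+o(n)$. Also, for $t\ge0$, intersecting $z+\Gamma_\zeta(t)$ with $Q$ changes its logarithmic mass by $o(n)$. To see this, apply Lemma~\ref{lem:mass}(i) to the common refinement of the unit grid and $\cP_{\lceil t\rceil+d\one}$. So after the replacement
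\begin{equation}\label{eq:Ilinear}
I(t)=\gamma^n\cdot t+o(n)\qquad\text{for }t\in[0,(2a+2)n]^\ell,
\end{equation}
and this is uniform in $t$ by monotonicity.

Write $U_j:=U^k(F^j\zeta)$, $S_j:=S^k(F^j\zeta)$, $m_j:=(A_j)_*m$, and $z_j:=A_jz$. Superscripts $U$ and $S$ denote images under the two projections of the splitting $U_j\oplus S_j$. Uniformly over integers $0\le j\le n$ and $an\le r\le(a+2)n$, we have
\begin{equation}\label{eq:marginals}
\begin{aligned}
-\log m_j^U(z_j^U+2^{-r}B)&=\textstyle\sum_{i\le k}\gamma_i^n(r+j\lambda_i)+o(n),\\
-\log m_j^S(z_j^S+2^{-r}B)&=\textstyle\sum_{i>k}\gamma_i^n(r+j\lambda_i)+o(n),\\
-\log m_j\bigl(z_j+2^{-r}(B\cap U_j+B\cap S_j)\bigr)&=\textstyle\sum_{i}\gamma_i^n(r+j\lambda_i)+o(n).
\end{aligned}
\end{equation}
Indeed, since $m$ lives on a unit cube, the first mass equals $m(z+\Gamma)$, where $\Gamma=\{v:|A_jv^U|\le2^{-r},\ |v^S|\le K\}$ and $K$ depends only on $\zeta$. Up to a factor $2^{o(n)}$, this body is $\Gamma_\zeta(t)$ with $t_i=r+j\lambda_i$ for $i\le k$ and $t_i=0$ for $i>k$. Now use \eqref{eq:Ilinear} and Lemma~\ref{lem:mass}. The other two lines follow in the same way. Define
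\begin{align*}
u(j,r)&:=\log m_j^U(z_j^U+2^{-r}B)+q_kr+\log\bigl|\det(A_j|_{U_0})\bigr|,\\
w(j,r)&:=-\log m_j^S(z_j^S+2^{-r}B).
\end{align*}
Then, with the same uniformity,
\begin{equation}\label{eq:uw}
\begin{aligned}
u(j,r)&=\textstyle\sum_{i\le k}(d_i-\gamma_i^n)(r+j\lambda_i)+o(n),\\
w(j,r)&=\textstyle\sum_{i>k}\gamma_i^n(r+j\lambda_i)+o(n).
\end{aligned}
\end{equation}

\emph{Step 2: tangent measures.} Choose an integer point $(j,r)$ uniformly in $[0,n)\times[an,(a+1)n)$, independently of the sample. Magnify $m_j$, $m_j^U$, and $m_j^S$ by the factor $2^r$, moving $z_j$, $z_j^U$, and $z_j^S$ respectively to the origin. Normalize the resulting measures $\rho_n,\alpha_n,\beta_n$ to give $B$ mass one. By Lemma~\ref{lem:mass}(ii),
\[
\E\rho_n(RB)\le CR^d\quad\text{and}\quad\E\bigl[1/\rho_n(R^{-1}B)\bigr]\le CR^d\qquad(R\ge1),
\]
and likewise for $\alpha_n$ and $\beta_n$. So these random measures are tight in the vague topology.

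Choose orthonormal bases of $U_j$ and $S_j$ as measurable functions of $F^j\zeta$. Along a subsequence, and jointly with these bases,
\[
\bigl(\xi^k_{x_j},U_j,S_j,D_{x_j}f_j,\rho_n,\alpha_n,\beta_n\bigr)\longrightarrow(\xi,U,S,A,\rho,\alpha,\beta)
\]
in law. The law of the first four entries does not depend on $n$. Thus, almost surely, $U\oplus S=\R^d$, the matrix $A$ is invertible, and $\xi$ satisfies \eqref{eq:GP}. The measures $\alpha$ and $\beta$ live on $U$ and $S$. By Fatou's lemma, the origin lies in the supports of $\rho$, $\alpha$, and $\beta$, and $\liminf_{R\to\infty}R^{-d}\rho(RB)<\infty$.

Given $(j,r)$, the triple $(\xi^k_{x_j},U_j,\rho_n)$ is determined by $m$, $z$, and the past of $F^j\zeta$. The conditional law of $S_j$ given this triple is therefore $\xi^k_{x_j}$. Testing against bounded continuous functions and passing to the limit, we find that
\begin{equation}\label{eq:condlaw}
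\text{the conditional law of $S$ given $(\xi,U,\rho)$ is $\xi$.}
\end{equation}

\emph{Step 3: $\rho$ is proportional to $\alpha*\beta$.} Let $\cD_0,\cD_1,\dots$ be the dyadic grids in the coordinates given by the chosen bases of $U_j$ and $S_j$, all translated by one independent vector that is uniform in the unit coordinate cube. Put $\pi_j:=m_j^U*m_j^S$ and
\[
\cM_i:=\sum_{P\in\cD_i}m_j(P)\log\frac{m_j(P)}{\pi_j(P)}.
\]
This is nonnegative and nondecreasing in $i$. At the level $i=(a+2)n$, \eqref{eq:marginals} and Lemma~\ref{lem:mass} show that $\log\bigl(m_j(\cD_i(z_j))/\pi_j(\cD_i(z_j))\bigr)=o(n)$. This quantity is a signed sum of three information functions of partitions which, with probability tending to one, have $2^{O(n)}$ atoms of positive mass. Its $L^2$ norm with respect to $z$ is then $O(n)$. Averaging over $z$ therefore gives $\cM_{(a+2)n}=o(n)$.

Fix an integer $b\ge1$. The average of $\cM_{r+b}-\cM_{r-b}$ over $r$ is at most $2b\,\cM_{(a+2)n}/n$, so this difference tends to zero in probability. By the chain rule, the difference is the mean over $z$ of the relative entropy, on $\cD_{r+b}$, of $m_j(\cdot\mid P)$ with respect to $\pi_j(\cdot\mid P)$, where $P=\cD_{r-b}(z_j)$. Pinsker's inequality gives
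\begin{equation}\label{eq:pinsker}
\sum_{P'\in\cD_{r+b}}\bigl|m_j(P'\mid P)-\pi_j(P'\mid P)\bigr|\longrightarrow0\quad\text{in probability.}
\end{equation}

After magnification, $m_j$ and $\pi_j$ become multiples of $\rho_n$ and $\alpha_n*\beta_n$. The atom $P$ becomes a coordinate cube of side $2^b$, divided into cells of side $2^{-b}$. The position of the origin in this cube is uniform and is independent of all the variables of Step~2. Hence, in the limit, the boundaries of the cells are almost surely null for $\rho$ and $\alpha*\beta$, and the cube has positive mass for both. Convolution passes to the limit because $U\oplus S=\R^d$. So \eqref{eq:pinsker} shows that, almost surely and for almost every position of the cube, $\rho$ and $\alpha*\beta$ give proportional masses to its cells. Letting $b\to\infty$, with the origin near the center of the cube, shows that $\rho$ is proportional to $\alpha*\beta$.

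In view of \eqref{eq:condlaw}, Lemma~\ref{lem:rigidity} now applies to almost every $(\xi,U,\rho)$. We conclude that, almost surely,
\begin{equation}\label{eq:dichotomy}
\text{$\alpha$ is a Lebesgue measure on $U$, or $\beta$ is a point mass at $0$.}
\end{equation}

\emph{Step 4: the Jacobian.} For $\epsilon,\epsilon'\in\{0,1\}$, put $\Gamma:=2^{-\epsilon'}(D_{x_j}f_j)^{-\epsilon}B$. Equivariance of the splitting gives
\begin{align*}
u(j+\epsilon,r+\epsilon')-u(j,r)&=\log\alpha_n(\Gamma)+q_k\epsilon'+\epsilon\log\bigl|\det(D_{x_j}f_j|_{U_j})\bigr|,\\
w(j+\epsilon,r+\epsilon')-w(j,r)&=-\log\beta_n(\Gamma).
\end{align*}
In a Skorokhod representation of the limit in Step~2, the first expression tends to zero in the first case of \eqref{eq:dichotomy}, and the second tends to zero in the second case. So the smaller of the oscillations of $u$ and $w$ on the corners of the random unit square tends to zero in probability.

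Cut each unit square along a diagonal, and extend $(u,w)$ affinely to the triangles. On each triangle, the Jacobian is a difference of two products. Each product pairs an increment of $u$ with an increment of $w$, one in $j$ and one in $r$. Condition on $(\zeta,m,j,r)$. By Lemma~\ref{lem:mass}(ii), the increments in $r$ have $L^4$ norm at most $C$, and those in $j$ have $L^4$ norm at most $C(1+\log L(f_j))$. Thus the Jacobian on either triangle of the random square tends to zero in probability, and its conditional $L^2$ norm is at most $C(1+\log L(f_j))$. By \eqref{eq:moment} it is uniformly integrable, so it tends to zero in $L^1$. In other words, the map $\Psi_n(\tau,\sigma):=\frac1n(u,w)(n\tau,n\sigma)$ on $[0,1]\times[a,a+1]$ satisfies
\[
\E\int|\det D\Psi_n|\longrightarrow0.
\]
In particular, the area of its image tends to zero in probability.

On the other hand, by \eqref{eq:uw}, $\Psi_n$ is uniformly within $o(1)$ of a linear map with bounded coefficients and determinant $\Theta(\gamma^n)$. By homotopy invariance of the degree, the image of $\Psi_n$ contains the image of the square under this linear map, except for an $o(1)$-neighborhood of its boundary. So its area is at least $\Theta(\gamma^n)-o(1)$. This proves \eqref{eq:theta}.
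\end{proof}

\subsection{A minimum principle}\label{sec:minimum}
Let $V$ be any profile, and put $H:=V\circ\iota$. Fix a smooth compactly supported probability density $\psi$ on $\R^\ell$, and set
\[
V_\delta(t):=\int V(t+\delta t')\psi(t')\dd t',\qquad g_i^\delta:=(\partial_iV_\delta)\circ\iota,\qquad b^\delta_{ii'}:=-\partial_i\partial_{i'}V_\delta.
\]
By Lemma~\ref{lem:profile}, $0\le g^\delta_i\le d_i$, and $b^\delta_{ii'}\ge0$ for $i\ne i'$. The chain rule gives
\begin{equation}\label{eq:transport}
(\partial_\tau-\lambda_i\partial_\sigma)g_i^\delta=\sum_{i'\ne i}(\lambda_i-\lambda_{i'})\,b^\delta_{ii'}\circ\iota.
\end{equation}
We use this identity twice. First it shows that $V$ is nearly linear near typical points of the plane $\iota(\R^2)$.

\begin{lemma}\label{lem:gradient}
There is a sequence $\delta\to0$ along which, almost surely, $g^\delta\to\kappa(\partial_\sigma H)$ almost everywhere on $\Omega$.
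\end{lemma}

\begin{proof}
Multiply \eqref{eq:transport} by $\lambda_i$ and sum over $i$. The right side becomes
\[
\sum_{i<i'}(\lambda_i-\lambda_{i'})^2\,b^\delta_{ii'}\circ\iota,
\]
and the left side is the divergence of a bounded vector field. The same holds for every translate of $V$. Integrating over $\Omega$, we obtain
\[
\int_\Omega b^\delta_{ii'}(\iota(p)+t)\dd p\le C'\qquad(i\ne i',\ t\in\R^\ell),
\]
where $C'$ depends only on $d$, $a$, and the exponents. Consider the defect of additivity
\[
\Delta(y,t):=\sum_i\bigl(V(y+t_ie_i)-V(y)\bigr)-\bigl(V(y+t)-V(y)\bigr).
\]
With $V_\delta$ in place of $V$, this is a sum over $i<i'$ of signed integrals of $b^\delta_{ii'}$ over rectangles of area $|t_it_{i'}|$, whose positions relative to $y$ depend only on $t$. Letting $\delta\to0$, we get $\int_\Omega|\Delta(\iota(p),t)|\dd p\le\ell^2C'|t|^2$.

Now let $\delta$ run through the negative powers of $2$. Then $\sum_\delta\delta^{-1}|\Delta(\iota(p),\delta t)|$ is integrable in $p$ for each $t$. By Fubini's and Rademacher's theorems, for almost every $p\in\Omega$ the following hold almost surely: $H$ is differentiable at $p$, and $\delta^{-1}\Delta(\iota(p),\delta t)\to0$ for all $t\in\Q^\ell$.

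Fix such a $p$, and let $\widehat V$ be any subsequential limit in law of the uniformly Lipschitz functions $V^{p,\delta}$. By Lemma~\ref{lem:profile}, it is a profile. Almost surely it has the form $\widehat V(t)=\sum_i\widehat V_i(t_i)$, and $\sum_i\widehat V_i(\sigma+\tau\lambda_i)$ is linear on $\R^2$. Applying $\prod_{i'\ne i}(\partial_\tau-\lambda_{i'}\partial_\sigma)$ in the sense of distributions shows that $\widehat V_i$ is a polynomial. Since it is Lipschitz and vanishes at $0$, it is linear. Proposition~\ref{prop:linear} now gives $\widehat V(t)=\kappa(\widehat V(\one))\cdot t$.

This holds for every subsequential limit, and $V^{p,\delta}(\one)\to\partial_\sigma H(p)$ almost surely. Hence $V^{p,\delta}(t)\to\kappa(\partial_\sigma H(p))\cdot t$ locally uniformly in probability, and so
\[
g^\delta(p)=-\int V^{p,\delta}(t)\nabla\psi(t)\dd t\longrightarrow\kappa(\partial_\sigma H(p))
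\]
in probability. By bounded convergence, this holds in $L^1$ jointly in $p$ and the randomness. We pass to an almost everywhere convergent subsequence.
\end{proof}

Since $\partial_\tau(V_\delta\circ\iota)=\sum_i\lambda_ig_i^\delta$, the lemma shows that almost surely
\begin{equation}\label{eq:HJ}
\partial_\tau H=\Lambda(\partial_\sigma H)\quad\text{almost everywhere on }\Omega.
\end{equation}
Almost everywhere solutions of \eqref{eq:HJ} are not determined by their initial values. The additional information we need comes from the signs in \eqref{eq:transport}.

\begin{proposition}\label{prop:minimum}
Every profile almost surely satisfies
\[
V(\lambda)\ge\Lambda(s)+\min_{|v|\le a}\bigl(V(v\one)-sv\bigr)\qquad\text{for all }s\in[0,d].
\]
\end{proposition}

\begin{proof}
Fix a realization for which the conclusion of Lemma~\ref{lem:gradient} holds. Fix $s$, and choose $i_0$ with $q_{i_0-1}\le s\le q_{i_0}$. The function $(g_i^\delta-\kappa_i(s))^+$ vanishes for $i<i_0$ and equals $g_i^\delta$ for $i>i_0$. Put $\chi_i:=0$ for $i<i_0$ and $\chi_i:=1$ for $i>i_0$, and let $\chi_{i_0}$ be the indicator of $\{g^\delta_{i_0}>\kappa_{i_0}(s)\}$. By \eqref{eq:transport}, almost everywhere
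\[
\sum_i(\partial_\tau-\lambda_i\partial_\sigma)\bigl(g_i^\delta-\kappa_i(s)\bigr)^+
=\sum_{i<i'}(\chi_i-\chi_{i'})(\lambda_i-\lambda_{i'})\,b^\delta_{ii'}\circ\iota\le0.
\]

Set
\[
Y(\tau,\sigma):=H(\tau,\sigma)-s\sigma-\Lambda(s)\tau-\min_{|v|\le a}\bigl(H(0,v)-sv\bigr).
\]
Then $Y(0,\cdot)\ge0$ on $[-a,a]$, and we must show that $Y(1,0)\ge0$. By \eqref{eq:HJ}, $\partial_\tau Y=\lambda_*\partial_\sigma Y$ for a measurable function $\lambda_*$ with $|\lambda_*|\le\max_i|\lambda_i|<a$. Since each $\kappa_i$ is nondecreasing, Lemma~\ref{lem:gradient} gives
\[
\sum_i\bigl(g_i^\delta-\kappa_i(s)\bigr)^+\to(\partial_\sigma Y)^+,\qquad
\sum_i\lambda_i\bigl(g_i^\delta-\kappa_i(s)\bigr)^+\to\lambda_*(\partial_\sigma Y)^+.
\]
Thus $\partial_\tau(\partial_\sigma Y)^+-\partial_\sigma(\lambda_*(\partial_\sigma Y)^+)\le0$ as a distribution on $\Omega$. Doubling this and subtracting the identity $\partial_\tau\partial_\sigma Y-\partial_\sigma(\lambda_*\partial_\sigma Y)=0$ gives
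\begin{equation}\label{eq:kruzhkov}
\partial_\tau|\partial_\sigma Y|-\partial_\sigma\bigl(\lambda_*|\partial_\sigma Y|\bigr)\le0.
\end{equation}

Let $Y^-:=\max\{-Y,0\}$ and $\varphi(\tau,\sigma):=(a(1-\tau)-|\sigma|)^+$. The product $Y^-\varphi$ is nonnegative and Lipschitz, and it vanishes on $\partial\Omega$. By approximation it may be used as a test function in \eqref{eq:kruzhkov}. Since $(\partial_\tau-\lambda_*\partial_\sigma)Y^-=0$ almost everywhere, we obtain
\[
0\le\int_\Omega|\partial_\sigma Y|\,Y^-(\partial_\tau-\lambda_*\partial_\sigma)\varphi
\le-\bigl(a-\max_i|\lambda_i|\bigr)\int_{\Omega\cap\{\varphi>0\}}|\partial_\sigma Y|\,Y^-.
\]
Hence $\nabla Y^-=0$ almost everywhere on the triangle $\Omega\cap\{\varphi>0\}$. As $Y^-$ vanishes on the base of this triangle, it vanishes at the apex $(1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The probability that \eqref{eq:linear} fails is a Borel function of $(x,m)$. So $p_n$ is universally measurable, and the Jankov--von Neumann theorem \cite[Theorem~18.1]{Kechris} gives a $\mu$-measurable choice $x\mapsto m_n^x$ that attains $p_n(x)$ to within $1/n$. Define samples by taking $m=m_n^{x_0}$. It suffices to show that \eqref{eq:linear} holds for $(f^{(n)},z)$ with probability tending to one.

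Every subsequence has a further subsequence along which $V_n$ converges to a profile $V$. By \eqref{eq:oseledets} and Lemma~\ref{lem:mass}, in probability,
\begin{align*}
-\log m(z+A_n^{-1}B)&=I(0)+nV_n(\lambda)+o(n),\\
-\log m(z+2^{-nv}B)&=I(0)+nV_n(v\one)+o(n)\qquad(v\in\cV).
\end{align*}
The function $v\mapsto V(v\one)-sv$ is $d$-Lipschitz. So Proposition~\ref{prop:minimum} gives, almost surely,
\[
V(\lambda)\ge\max_{s\in[0,d]}\Bigl(\Lambda(s)+\min_{v\in\cV}\bigl(V(v\one)-sv\bigr)\Bigr)-\frac\ep2.
\]
Both sides are continuous functions of finitely many values of $V$. The same inequality therefore holds for $V_n$, with $3\ep/4$ in place of $\ep/2$, with probability tending to one. This gives \eqref{eq:linear}.
\end{proof}

\subsection{Moment estimates}\label{sec:moment}
We return to the nonlinear dynamics, and assume that $h>0$. Fix $0<s_*<\dimL(\mu)$. By concavity, there is $\ep>0$ with
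\begin{equation}\label{eq:gain}
h+\Lambda(s)\ge4\ep\qquad(0\le s\le s_*).
\end{equation}
Let $\cV$ and $p_n$ be as in Theorem~\ref{thm:linear}, and fix an integer $b\ge a$ with $b>\int\log L\dd\nu$. Let $R\ge1$ be a constant to be chosen below. For $n\ge R$, put
\[
\eta:=\nu^{*n},\qquad\theta:=R/n,\qquad Z_r(m):=\sum_{Q\in\cQ_r}m(Q)^{1+\theta}.
\]
We will use the following consequence of convexity. If every atom of a partition $\cP$ meets at most $N$ atoms of a partition $\cP'$, then
\begin{equation}\label{eq:convexity}
\sum_{P\in\cP}m(P)^{1+\theta}\le N^\theta\sum_{P\in\cP}\sum_{P'\in\cP'}m(P\cap P')^{1+\theta}\le N^\theta\sum_{P'\in\cP'}m(P')^{1+\theta}.
\end{equation}

For each $n$, choose a Borel set $M_n\subset\{p_n\le2^{-Rd(a+b)}\}$, a compact set $\cK_n\subset\{L\le2^{bn}\}$, and an integer $r_0$. Define the good set
\[
\cG_n:=\bigl\{(f,x)\in\cK_n\times M_n:J_r(f,x)\ge2^{n(h-\ep)}\text{ for all }r\ge r_0\bigr\}.
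\]
By Theorem~\ref{thm:linear}, the law of large numbers, and Lemma~\ref{lem:entropy}, for each fixed $R$ these choices can be made so that $(\eta\otimes\mu)(\cG_n)\to1$.

We penalize the other pairs by a weight. For a finite measure $m$ on $M$, define
\[
\varphi_n(f,x):=\bigl(d\log L(f)+2\ep n\bigr)1_{\cG_n^c}(f,x),\qquad
Tm:=\int f_*\bigl(2^{-\theta\varphi_n(f,\cdot)}m\bigr)\dd\eta(f).
\]
The variables $\frac1n\log L(f^{(n)})\le\frac1n\sum_{j<n}\log L(f_j)$ are uniformly integrable, so
\begin{equation}\label{eq:penalty}
\int\varphi_n\dd(\eta\otimes\mu)=o(n).
\end{equation}

\begin{lemma}\label{lem:step}
There is $C_1$, depending only on $M$ and $\#\cV$, with the following property. For all $R\ge1$ and $n\ge R$, there is $r_1\ge bn$ such that
\[
Z_r(Tm)\le C_12^{-2\theta\ep n}\max_{v\in\Z,\ |v|\le an}2^{\theta sv}Z_{r+v}(m)
\]
for every finite measure $m$, every $r\ge r_1$, and every $s\in[0,s_*]$.
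\end{lemma}

\begin{proof}
Write $Tm=m_{\mathrm g}+m_{\mathrm b}$ for the contributions of $\cG_n$ and of its complement. Then $Z_r(Tm)\le2Z_r(m_{\mathrm g})+2Z_r(m_{\mathrm b})$. By \eqref{eq:convexity}, $Z_r(f_*m)\le CL(f)^{d\theta}Z_r(m)$. So Jensen's inequality gives
\[
Z_r(m_{\mathrm b})\le\int L(f)^{-d\theta}2^{-2\theta\ep n}Z_r(f_*m)\dd\eta(f)\le C2^{-2\theta\ep n}Z_r(m).
\]

Let $m'$ be the restriction of $m$ to $M_n$, and let $Q\in\cQ_r$ with $r\ge r_0$. A map $f$ can contribute to $m_{\mathrm g}(Q)$ only if $\mu(f^{-1}Q)\ge2^{n(h-\ep)}\mu(Q)>0$. By stationarity, the set of such maps has $\eta$-measure at most $2^{-n(h-\ep)}$. H\"older's inequality therefore gives
\[
Z_r(m_{\mathrm g})\le2^{-\theta n(h-\ep)}\int_{\cK_n}Z_r(f_*m')\dd\eta(f).
\]
In view of \eqref{eq:gain}, it remains to prove that for large $r$,
\begin{equation}\label{eq:local}
\int_{\cK_n}Z_r(f_*m')\dd\eta(f)\le C2^{-\theta n(\Lambda(s)-\ep)}\sum_{v\in\cV\cup\{0\}}2^{\theta snv}Z_{r+\lfloor nv\rfloor}(m').
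\end{equation}

For $f\in\cK_n$, each atom of $f^{-1}\cQ_r$ meets at most $C$ atoms of $\cQ_{r-bn}$. The right side of \eqref{eq:local} is additive over the atoms of $\cQ_{r-bn}$. By \eqref{eq:convexity} and homogeneity, we may thus assume that $m'$ is a probability measure on a single atom $P\in\cQ_{r-bn}$. Choose $x\in P\cap M_n$, and take $r_1$ so large that \eqref{eq:linearize} applies to $\cK_n$ on every such atom.

Let $\bar m$ be the image of $m'$ under $y\mapsto\bar y:=c_02^r\Pi_x(y-x)$, where $c_0>0$ is a small constant depending only on $M$. For $y,y'\in P$ and $f\in\cK_n$, \eqref{eq:linearize} gives the implications
\begin{align*}
\cQ_r(f(y))=\cQ_r(f(y'))&\ \Longrightarrow\ \bar y'\in\bar y+(D_xf)^{-1}B,\\
\bar y'\in\bar y+2^{-nv}B&\ \Longrightarrow\ |y-y'|\le C2^{-r-nv}.
\end{align*}
These yield, respectively,
\begin{gather*}
Z_r(f_*m')\le\int\bar m\bigl(z+(D_xf)^{-1}B\bigr)^\theta\dd\bar m(z),\\
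\int\bar m(z+2^{-nv}B)^\theta\dd\bar m(z)\le CZ_{r+\lfloor nv\rfloor}(m').
\end{gather*}
Integrate the first inequality over $f$. By the second, the pairs $(f,z)$ that satisfy \eqref{eq:linear} for $\bar m$ contribute at most the right side of \eqref{eq:local}. The remaining pairs contribute at most $p_n(x)\le2^{-Rd(a+b)}$. Since $P$ contains at most $C2^{dbn}$ atoms of $\cQ_r$, we have $Z_r(m')\ge C^{-1}2^{-Rdb}$. Also $\theta n\Lambda(s)\le Rda$. So this contribution is absorbed by the term $v=0$ in \eqref{eq:local}.
\end{proof}

Since $C_1$ does not depend on $R$ or $n$, we can now fix $R$ so that $2^{R\ep}\ge2C_1$.

\begin{lemma}\label{lem:iterate}
Fix $n\ge R$, and put $N_r:=\lceil s_*r/(\ep n)\rceil$. There is $C_2$, which may depend on $n$, such that $Z_r(T^{N_r}\mu)\le C_22^{-\theta s_*r}$ for all $r\ge0$.
\end{lemma}

\begin{proof}
We compare with a smoothed version of $\min\{s_*r,\ep nN\}$. Put $\beta:=\theta^{-1}(s_*an)^{-2}$ and
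\[
\Phi(N,r):=-\frac1\beta\log\bigl(2^{-\beta s_*r}+2^{-\beta\ep nN}\bigr)-s_*r_1.
\]
Then $\partial_N\Phi\le\ep n$, $0\le\partial_r\Phi\le s_*$, and $|\partial_r^2\Phi|\le\beta s_*^2$. We claim that $Z_r(T^N\mu)\le2^{-\theta\Phi(N,r)}$ for all integers $N,r\ge0$.

If $N=0$ or $r\le r_1$, then $\Phi\le0$, and the claim holds because $T^N\mu$ has mass at most one. Suppose the claim holds for $N$. Let $r>r_1$ and $s:=\partial_r\Phi(N,r)$. For $|v|\le an$, Taylor's theorem gives $\Phi(N,r+v)\ge\Phi(N,r)+sv-1/\theta$. By Lemma~\ref{lem:step} and the choice of $R$,
\[
Z_r(T^{N+1}\mu)\le2C_12^{-2\theta\ep n}2^{-\theta\Phi(N,r)}\le2^{-\theta(\Phi(N,r)+\ep n)}\le2^{-\theta\Phi(N+1,r)}.
\]
This proves the claim. The lemma follows, since $\Phi(N_r,r)\ge s_*r-1/\beta-s_*r_1$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:upper}}\label{sec:final}
Both proofs use Birkhoff averages for $F^{-n}$, which need not be ergodic. We use only that their limit is a conditional expectation, and that conditional expectation is a contraction of $L^1$.

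\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $\dimL(\mu)<d$. Choose $i$ with $q_{i-1}\le\dimL(\mu)<q_i$. By the definition of $\dimL(\mu)$, the number $\chi:=-\lambda_i$ is positive, and
\[
h+e=\chi\dimL(\mu),\qquad\text{where }e:=\sum_{i'}d_{i'}(\lambda_{i'}+\chi)^+.
\]
Let $\eta:=\nu^{*n}$ and $v:=\lceil\chi n\rceil$. For a compact set $\cK\subset G$, define
\[
W(f,x):=\begin{cases}C\prod_{k=1}^d\max\{1,2^v\sigma_k(D_xf)\},&f\in\cK,\\ C(2^vL(f))^d,&f\notin\cK.\end{cases}
\]
By \eqref{eq:linearize}, for a suitable $C$ there is $r_0$ such that $f(\cQ_r(x))$ meets at most $W(f,x)$ atoms of $\cQ_{r+v}$, for all $f$, $x$, and $r\ge r_0$. Take $\cK$ so large that its complement contributes at most $1$ to $\int\log W\dd(\eta\otimes\mu)$. Then $\frac1n\log W(f^{(n)},x_0)\to e$ in $L^1(\PP)$.

Fix $\delta>0$. Let $g_1,\dots,g_N$ be independent with law $\eta$, and write $y_j:=g_j\circ\dots\circ g_1(y)$ for $y=y_0\in M$. Let $Y$ be the set of $y$ for which
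\begin{equation}\label{eq:typical}
\prod_{j<N}W(g_{j+1},y_j)\le2^{Nn(e+\delta)}\quad\text{and}\quad\prod_{j<N}J(g_{j+1},y_j)\le2^{Nn(h+\delta)}.
\end{equation}
The itineraries $(\cQ_{r_0+jv}(y_j))_{0\le j\le N}$ of points of $M$ form a forest with $\#\cQ_{r_0}$ roots. Along the itinerary of $y$, the vertex at depth $j$ has at most $W(g_{j+1},y_j)$ children. Give each root mass one, and divide the mass of each vertex equally among its children. The itinerary of a point of $Y$ then receives mass at least $2^{-Nn(e+\delta)}$. So the points $y_N$ with $y\in Y$ lie in at most $\#\cQ_{r_0}\cdot2^{Nn(e+\delta)}$ atoms of $\cQ_{r_0+Nv}$. By the second inequality in \eqref{eq:typical}, the image of $\mu|_Y$ under $y\mapsto y_N$ is at most $2^{Nn(h+\delta)}\mu$. Therefore
\[
\mu\bigl\{y\in Y:\mu(\cQ_{r_0+Nv}(y_N))\le2^{-Nn(h+e+3\delta)}\bigr\}\le\#\cQ_{r_0}\cdot2^{-Nn\delta}.
\]

Apply this with $y=x_{-Nn}$, taking for $g_1,\dots,g_N$ the consecutive blocks of $n$ maps between times $-Nn$ and $0$. Then $y_N=x_0$. By Birkhoff's theorem and the $L^1$ convergence of $\frac1n\log W$ and $\frac1n\log J$, the event that \eqref{eq:typical} holds for all large $N$ has probability tending to one as $n\to\infty$. On this event, the Borel--Cantelli lemma gives, almost surely,
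\[
\overline d_\mu(x_0)\le\frac{n(h+e+3\delta)}{v}\le\dimL(\mu)+\frac{3\delta}\chi.
\]
Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $h=0$ and $\lambda_1<0$, then $\dimL(\mu)=0$, and Theorem~\ref{thm:upper} suffices. Assume that $h>0$, and use the notation of Section~\ref{sec:moment}.

Fix $\delta>0$, and let $O_r$ be the union of the atoms of $\cQ_r$ of $\mu$-measure at least $2^{-(s_*-4\delta)r}$. There are at most $2^{(s_*-4\delta)r}$ such atoms. By H\"older's inequality and Lemma~\ref{lem:iterate},
\[
T^{N_r}\mu(O_r)\le\bigl(2^{\theta(s_*-4\delta)r}Z_r(T^{N_r}\mu)\bigr)^{1/(1+\theta)}\le C_32^{-2\theta\delta r},
\]
where $C_3$ does not depend on $r$. Let $\Sigma_N$ be the sum of the values of $\varphi_n(f^{(n)},x_0)$ at $F^{-n}\zeta,\dots,F^{-Nn}\zeta$. By the definition of $T$,
\[
T^N\mu(O_r)=\E\bigl[2^{-\theta\Sigma_N}1_{O_r}(x_0)\bigr].
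\]
It follows that
\[
\PP\bigl(x_0\in O_r,\ \Sigma_{N_r}\le\delta r\bigr)\le C_32^{-\theta\delta r},
\]
which is summable in $r$. By Birkhoff's theorem, $\Sigma_{N_r}/r$ converges almost surely to a nonnegative limit with mean $\frac{s_*}{\ep n}\int\varphi_n\dd(\eta\otimes\mu)$. By \eqref{eq:penalty}, the probability that this limit is less than $\delta$ tends to one as $n\to\infty$. On that event, almost surely $x_0\notin O_r$ for all large $r$. The sets $O_r$ do not depend on $n$, so $\mu$-almost every $x$ lies in only finitely many of them.

By Lemma~\ref{lem:mass}(i) in the ambient space and the Borel--Cantelli lemma, $\mu$-almost every $x$ also satisfies $\mu(B(x,2^{-r}))\le r^2\mu(\cQ_r(x))$ for all large $r$. Thus $\underline d_\mu(x)\ge s_*-4\delta$ almost everywhere. Let $\delta\to0$ and $s_*\to\dimL(\mu)$ along sequences, and combine the result with Theorem~\ref{thm:upper}.
\end{proof}

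\appendix

\section{Verifying general position}\label{app}

\subsection{Two criteria}
The first criterion is a zero--one law.

\begin{lemma}\label{lem:zeroone}
Suppose there is $c<1$ such that $\xi^k_x\{S:S\cap W\ne\{0\}\}\le c$ for $\mu$-almost every $x$ and every $q_k$-plane $W\subset T_xM$. Then \eqref{eq:GP} holds for this $k$.
\end{lemma}

\begin{proof}
Fix a typical $x$ and any $W$. The conditional probability of the event $S^k(\omega,x)\cap W\ne\{0\}$ given $f_0,\dots,f_{j-1}$ equals $\xi^k_{x_j}\{S:S\cap A_jW\ne\{0\}\}$, which is almost surely at most $c$. By the martingale theorem it converges to the indicator of the event. So the event is null.
\end{proof}

The second can be checked in finite time. For $1\le q<d$ and a $q$-plane $W\subset T_xM$, put
\[
\Xi_q(f,x,W):=2\log\bigl|\det(D_xf|_W)\bigr|-\log\|{\wedge^{q-1}}D_xf\|-\log\|{\wedge^{q+1}}D_xf\|.
\]

\begin{lemma}\label{lem:criterion}
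Suppose there is $n$ such that $\int\Xi_q(f,x,W)\dd\nu^{*n}(f)\ge0$ for all $q$, $x$, and $W$. Then $(\nu,\mu)$ is in general position for every ergodic stationary measure $\mu$.
\end{lemma}

\begin{proof}
Fix a typical $x$, put $q=q_k$, and fix any $q$-plane $W\subset T_xM$. Let $g_i:=f_{(i+1)n-1}\circ\dots\circ f_{in}$. Determinants are multiplicative and norms are submultiplicative, so
\[
\Xi_q(f^{(Nn)},x,W)\ge\sum_{i<N}\Xi_q(g_i,x_{in},A_{in}W).
\]
Each summand has nonnegative conditional expectation given the preceding blocks. Its absolute value is at most $4d\log L(g_i)$, and these bounds are i.i.d.\ and integrable. Truncate according to the size of $L(g_i)$. Apply the strong law for bounded martingale differences to the truncated terms, and the ordinary strong law to the tails of the bounds. This gives $\liminf_N\frac1N\Xi_q(f^{(Nn)},x,W)\ge0$ almost surely.

If $W$ contains a nonzero vector of $S^k(\omega,x)$, then its volume grows at rate at most $\Lambda(q-1)+\lambda_{k+1}$. Since $\Lambda(q+1)=\Lambda(q-1)+\lambda_k+\lambda_{k+1}$, we would then have $\limsup_N\frac1{Nn}\Xi_q(f^{(Nn)},x,W)\le\lambda_{k+1}-\lambda_k<0$. So this event has probability zero.
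\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
We may assume that $\ell=2$. Let $c(x)$ be the largest mass that $\xi^1_x$ gives to a single line. Equivariance of the slow line gives $c(x)\le\int c(f(x))\dd\nu(f)$. By stationarity this is an equality almost everywhere, and by ergodicity $c$ is almost everywhere constant. If $c=1$, the slow line depends only on $x$. If $c<1$, then Lemma~\ref{lem:zeroone} and Theorem~\ref{thm:main} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
We use two standard facts. Let $g^{(n)}$ be a product of $n$ i.i.d.\ invertible matrices such that $\log\|g^{\pm1}\|$ are integrable and the Zariski closure of the generated group contains the special linear group. First, the Lyapunov exponents $\chi_1>\chi_2>\cdots$ are simple \cite{GM}. Second, since the exterior powers are irreducible,
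\[
\tfrac1n\E\log|({\wedge^q}g^{(n)})w|\longrightarrow\chi_1+\dots+\chi_q
\]
uniformly over unit $q$-vectors $w$ \cite[Theorem~4.28]{BQ}.

In case (i), these facts show that $\frac1n\int\Xi_q\dd\nu_0^{*n}\to\chi_q-\chi_{q+1}>0$ uniformly in $(x,W)$.

In case (ii), let $x$ be the line spanned by a unit vector $y$, and identify $T_xM$ with $y^\perp$. For $w\in\wedge^qy^\perp$ we have
\[
|({\wedge^q}D_xg)w|=\frac{|({\wedge^{q+1}}g)(y\wedge w)|}{|gy|^{q+1}}.
\]
If $w$ is a unit $q$-vector representing $W$, it follows that
\[
\Xi_q(g,x,W)\ge2\log|({\wedge^{q+1}}g)(y\wedge w)|-\log\|{\wedge^q}g\|-\log\|{\wedge^{q+2}}g\|.
\]
The mean of the right side under $\nu_0^{*n}$, divided by $n$, tends uniformly to $\chi_{q+1}-\chi_{q+2}>0$. Similarly, $\frac1n\int\log\|D_xg\|\dd\nu_0^{*n}(g)\le\chi_2-\chi_1+o(1)$ uniformly in $x$.

In both cases, then, there is $n$ with
\[
\inf_{q,x,W}\int\Xi_q(f,x,W)\dd\nu_0^{*n}(f)>0\quad\text{and}\quad\sup_x\int\log\|D_xf\|\dd\nu_0^{*n}(f)<0.
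\]
For finitely supported laws, these inequalities persist under small perturbations, by compactness of the Grassmann bundles. The first gives general position by Lemma~\ref{lem:criterion}. The second gives $\lambda_1<0$ by subadditivity. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:set}]
Let $s_0:=\max\{s\in[0,d]:P(s)\ge0\}$. Feng--Simon \cite{FS1} prove that the upper box dimension of the attractor of any $C^1$ iterated function system is at most $s_0$. Fix $0\le s<s_0$. Since $P$ is strictly decreasing, $P(s)>0$. We show that $K$ carries an exact dimensional measure of dimension at least $s$.

By separation, $\cF^\Z$ is homeomorphic to $\cF^\N\times K$. By \cite{BG}, the derivative cocycle over $\cF^\Z$ has a continuous dominated splitting into lines $E_1,\dots,E_d$. Hence $\log\phi^s(D_{x_0}f^{(n)})$ differs by a bounded amount from the $n$th Birkhoff sum of the continuous function $\sum_i\kappa_i(s)\log\|D_{x_0}f_0|_{E_i}\|$. In particular, it varies by $o(n)$ once $f_0,\dots,f_{n-1}$ are fixed.

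Let $\nu_n$ be the law on $\cF^n$ with weights proportional to $\max_{x\in K}\phi^s(D_xf)$, and let $\mu_n$ be its stationary measure, which is unique and is supported on $K$. Its Furstenberg entropy is the Shannon entropy of $\nu_n$. So for the pair $(\nu_n,\mu_n)$,
\[
h+\Lambda(s)\ge\log\sum_{f\in\cF^n}\max_{x\in K}\phi^s(D_xf)-o(n)=nP(s)-o(n).
\]
Fix $n$ for which this is positive. Then $\dimL(\mu_n)\ge s$.

The spaces $S^k(\omega,x)$ are continuous in $(\omega,x)$. By hypothesis, each pair $(x,W)$ therefore has a neighborhood on which $S^k(\omega,\cdot)$ is transverse to the given plane for all $\omega$ in some cylinder. Every cylinder has positive probability under $\nu_n^{\otimes\N}$. By compactness, the hypothesis of Lemma~\ref{lem:zeroone} holds for each $k$. Theorem~\ref{thm:main} now gives $\dim(\mu_n)\ge s$, so $K$ has Hausdorff dimension at least $s$.
\end{proof}

\end{document}
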